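# Globally generated vector bundles on Pⁿ with c₁ < n: a proof of the Anghel–Coandă–Manolache conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the globally generated vector bundles on $\mathbb P^n$ with $c_1\le n-1$, for every $n$ and every rank. This proves a conjecture of Anghel, Coandă and Manolache, previously known for $n\le 6$. In particular, every such bundle of rank at most $n-2$ splits. The main tool is a second-order analogue of Kempf's splitting criterion.

## 1. Introduction

We work over $\mathbb C$. Write $S=\mathbb C[x_0,\dots,x_n]$, $\Omega=\Omega^1_{\mathbb P^n}$ and $H^q_*(E)=\bigoplus_t H^q(E(t))$.

Globally generated bundles on $\mathbb P^n$ have so far been classified one value of $c_1$ at a time:

- $c_1\le2$, by Sierra and Ugaglia [SU1];
- $c_1=3$, by Anghel and Manolache [AM] and by Sierra and Ugaglia [SU2];
- $c_1=4,5$, by Anghel, Coandă and Manolache [ACM1, ACM2].

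Ballico, Huh and Malaspina [BHM] studied the same problem for reflexive sheaves with $c_1\le 2$ that are spanned in codimension two.

For a globally generated bundle $E$, define $P(E)$ by
$$0\to P(E)^\vee\to H^0(E)\otimes\mathcal O\to E\to 0 .$$
Call $E$ *reduced* if $H^0(E^\vee)=H^1(E^\vee)=0$. We use the following elementary facts from [ACM1, Introduction and §1]. Every globally generated bundle has the form $\mathcal O^t\oplus (E'/\mathcal O^s)$ with $E'$ reduced and globally generated. The bundle $P(E)$ is reduced and has the same $c_1$ as $E$. If $E$ is reduced, then $P(P(E))\cong E$. Finally, $P(\Omega(2))\cong\Omega^{n-2}(n-1)$.

Our main result is Conjecture 0.3 of [ACM1].

**Theorem A.** *Let $E$ be a reduced globally generated bundle on $\mathbb P^n$ with $1\le c_1(E)\le n-1$. Then one of the following holds.*

1. *$E\cong A\oplus P(B)$, where $A$ and $B$ are (possibly zero) direct sums of ample line bundles.*
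2. *$c_1(E)=n-1$, and $E\cong\Omega(2)$ or $E\cong\Omega^{n-2}(n-1)$.*

The conjecture was verified for $n\le5$ in [ACM1] and for $n=6$ in [ACM2]. The latter paper remarks that its method does not seem to work for $c_1>5$. To my knowledge, every case $n\ge7$ was open. The bound is sharp: for $c_1=n$ further bundles occur, related to the Sasakura bundle on $\mathbb P^4$ and the Horrocks bundle on $\mathbb P^5$ [ACM1, ACM2].

The first consequence settles the splitting problem for bundles of small rank in this range. The rank two case was known [APW].

**Corollary B.** *A bundle of rank at most $n-2$ on $\mathbb P^n$ is a direct sum of line bundles if it is either globally generated with $c_1\le n-1$, or nef with $c_1\le n-2$.*

The second is an analogue, for every $c_1$, of the automatic spannedness found in [BHM]. It needs a stronger hypothesis on the codimension.

**Corollary C.** *Let $\mathcal F$ be a reflexive sheaf on $\mathbb P^n$ with $c_1=d$, where $1\le d\le n-2$. Suppose that $\mathcal F$ is locally free and spanned outside a closed set of codimension at least $d+3$. Then there is an exact sequence*
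$$0\to B^\vee\to A\oplus\mathcal O^k\to\mathcal F\to0$$
*with $A,B$ sums of ample line bundles. In particular, $\mathcal F$ is spanned everywhere.*

Write $\operatorname{hd}E\le1$ if $H^q_*(E)=0$ for $1\le q\le n-2$. Equivalently, the $S$-module $H^0_*(E)$ has projective dimension at most one. Kempf [Ke] proved that $E$ splits if $H^1(\mathcal End\,E(-t))=0$ for all $t>0$. Our main tool is a criterion of the same kind involving $H^2$.

**Theorem D.** *Let $E$ be any vector bundle on $\mathbb P^n$, $n\ge3$. Assume:*

1. *$H^1_*(E)=H^{n-2}_*(E)=0$;*
2. *the $t$ for which $H^q(E(t))\ne0$ for some $1\le q\le n-2$ lie among $n$ consecutive integers;*
3. *$H^2(\mathcal End\,E(-2))=0$.*

*Then $\operatorname{hd}E\le 1$.*

Section 2 proves Theorem D. Section 3 supplies its hypotheses for $c_1\le n-2$, using vanishing theorems on the projectivization of $E$, which is a Fano manifold. Section 4 treats $c_1=n-1$ through the second extremal contraction of that manifold. Section 5 completes the proofs. For the vanishing theorems of Kodaira–Nakano, Kawamata–Viehweg and Le Potier, see [La].

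## 2. The homological criterion

Complexes of graded $S$-modules have a cohomological degree and an internal degree. A subscript on $\operatorname{Ext}$ or $\operatorname{End}$ denotes internal degree.

**Proposition 2.1.** *Let $N$ be a bounded complex of graded $S$-modules. Suppose its cohomology is nonzero, has finite length, and lies in $n$ consecutive internal degrees. Then $\operatorname{Ext}^2_S(N,N)_{-2}\neq0$.*

*Proof.* Suppose that this group vanishes. Let $(F,\delta)$ be the minimal graded free resolution of $N$, and fix a homogeneous basis of $F$. Let $g$ be the least internal degree of a basis element.

We have $F\otimes\mathbb C\simeq N\otimes^L\mathbb C$, and the Koszul resolution of $\mathbb C$ is generated in degrees $0,\dots,n+1$. Hence all basis elements have internal degree in $[g,g+2n]$. Let $G\subset F$ be the $S$-span of those of degree $g$. By minimality, $\delta G=0$.

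Let $K=S\otimes\Lambda(e_0,\dots,e_n)$ be the Koszul dg algebra. Here $e_l$ has cohomological degree $-1$ and internal degree $1$, and the differential is $\iota e_l=x_l$. Consider the dg algebra $K\otimes_S\operatorname{End}_S(F)$ of $K$-linear endomorphisms of $K\otimes_S F$. An element of bidegree $(0,0)$ is a sum
$$b=\sum_j b_j,\qquad b_j\in\Lambda^j\otimes\operatorname{End}^j(F)_{-j},$$
and the differential is given by $\partial b_j=\iota b_j+(-1)^j[\delta,b_j]$.

Let $\mathcal Z$ be the space of cocycles of bidegree $(0,0)$ of the form $b_0+b_1$, and put $R=\{b_0: b\in\mathcal Z\}$.

*Step 1: $R$ is an algebra.* Clearly $1\in R$. For $b,b'\in\mathcal Z$, the product $bb'$ is a cocycle with components in $\Lambda^0,\Lambda^1,\Lambda^2$. Its last component is killed by $[\delta,-]$, so it defines a class in $\Lambda^2\otimes\operatorname{Ext}^2(N,N)_{-2}=0$. It therefore equals $[\delta,c]$ for some $c\in\Lambda^2\otimes\operatorname{End}^1(F)_{-2}$. Then $bb'-\partial c$ lies in $\mathcal Z$ and has $\Lambda^0$-component $b_0b_0'$.

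*Step 2: $R$ contains the projection onto $G$.* Let $\theta$ be the $S$-linear endomorphism of $F$ that multiplies each basis element by its internal degree. Put $\delta_l=\partial\delta/\partial x_l$; these matrices represent the Atiyah class of $F$. Euler's formula gives $[\delta,\theta]=\sum x_l\delta_l$. Differentiating $\delta^2=0$ gives $[\delta,\delta_l]=0$. Hence
$$\theta-\sum_l e_l\otimes\delta_l\in\mathcal Z,$$
so $\theta\in R$. The projection $\varepsilon$ onto $G$ along the other basis elements is a polynomial in $\theta$. By Step 1 there is a cocycle $b=\varepsilon+b_1\in\mathcal Z$.

*Step 3: $b^n$ maps $F$ into $K\otimes G$.* For degree reasons $b_1$ kills $G$. Thus $b$ is the identity on $K\otimes G$, and it induces a chain endomorphism
$$\bar b=\sum_l e_l\otimes\beta_l$$
of $K\otimes(F/G)$ with no $\Lambda^0$-component. The $\Lambda^0$-component of the equation $\partial\bar b=0$ reads $\sum x_l\beta_l=0$. So the matrices $\beta_l$ have no nonzero constant entries.

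Since $\beta_l$ has internal degree $-1$, it sends a basis element of degree $\gamma$ into the span of the basis elements of degree at most $\gamma-2$. The basis of $F/G$ has degrees in $[g+1,g+2n]$. Therefore $\bar b^{\,n}=0$.

*Step 4: contradiction.* Let $K_{\le n}=S\otimes\Lambda^{\le n}$, a subcomplex of $K$. By Step 3, $b^n$ restricts to a chain map $F\to K_{\le n}\otimes G$ extending the inclusion $G\to K_{\le n}\otimes G$.

Sheafify on $\mathbb P^n$ and twist by $\mathcal O(g)$. Then $G$ becomes a nonzero sum of shifts of $\mathcal O$. The terms of $\widetilde K_{\le n}$ other than $\mathcal O$ are sums of $\mathcal O(-1),\dots,\mathcal O(-n)$, which have no cohomology. So the inclusion induces an isomorphism of nonzero hypercohomology spaces. But it factors through $\widetilde F(g)$, which is exact because $N$ has finite length cohomology. This is a contradiction. ∎

*Proof of Theorem D.* For $n\le4$ there is nothing to prove, so let $n\ge 5$. Regard $X=\bigoplus_t R\Gamma(E(t))$ as a complex of graded $S$-modules, as in Horrocks' correspondence. Put $M=\tau_{\le0}X$ and $M'=\tau_{\le n-2}X$, and form the triangles
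$$M\to M'\to N,\qquad M'\to X\to C .$$
By (1), $N$ lies in cohomological degrees $[2,n-3]$ and $M'$ lies in degrees $\le n-3$. The complex $C$ lies in degrees $\ge n-1$. We must show that $N=0$. By (2) and Proposition 2.1, it suffices to show that $\operatorname{Ext}^2(N,N)_{-2}=0$.

For degree reasons, $\operatorname{Ext}^1(M,N)=0$ and $\operatorname{Ext}^1(M',C)=0$. This gives injections
$$\operatorname{Ext}^2(N,N)\hookrightarrow\operatorname{Ext}^2(M',N),\qquad \operatorname{Ext}^2(M',M')\hookrightarrow\operatorname{Ext}^2(M',X)=H^2_*(\mathcal End\,E).$$
The last equality holds because $M'$ sheafifies to $E$.

Let $\mathfrak m=(x_0,\dots,x_n)$. Since $R\Gamma_{\mathfrak m}X=0$ and $C$ has $\mathfrak m$-torsion cohomology, $R\Gamma_{\mathfrak m}M'=C[-1]$. This lies in degrees $\ge n$. The complex $M'$ is perfect, so local duality puts $R\operatorname{Hom}(M',S)$ in degrees $\le1$. The same then holds for
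$$R\operatorname{Hom}(M',M)=R\operatorname{Hom}(M',S)\otimes^LM.$$
Thus $\operatorname{Ext}^3(M',M)=0$, and $\operatorname{Ext}^2(M',M')\to\operatorname{Ext}^2(M',N)$ is surjective.

Hence $\operatorname{Ext}^2(N,N)_{-2}$ is a subquotient of $H^2(\mathcal End\,E(-2))=0$. ∎

## 3. Vanishing for nef bundles

Let $n\ge3$, and let $E$ be a nef bundle of rank $r\ge2$ with $c_1(E)=d\le n-1$. Put $i=n+1-d\ge2$. Let $\pi\colon Y=\operatorname{Proj}\operatorname{Sym}E\to\mathbb P^n$, with tautological class $\xi$ and $H=\pi^*\mathcal O(1)$, and put $m=\dim Y$. Then
$$-K_Y=r\xi+iH,$$
and $a\xi+bH$ is ample for $a,b>0$. We usually omit pullbacks from the notation.

**Lemma 3.1.**

- (a) *If $1\le q\le n-2$ and $H^q(E(t))\ne0$, then $-d\le t\le -i$.*
- (b) *For every $t$, $H^2(\mathcal End\,E(t))$ injects into $H^2(Y,T_Y(tH))$. The latter group vanishes for $t>-i$.*

*Proof.* Let $t>-i$. Kodaira vanishing gives $H^q(E(t))=H^q(Y,\xi+tH)=0$ for $q\ge1$. Since $T_Y=\Omega_Y^{m-1}(-K_Y)$, Nakano vanishing gives
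$$H^q(Y,T_Y(tH))=H^q(Y,T_Y(tH-\xi))=0\qquad(q\ge2).$$
Now use the sequences
$$0\to\mathcal O_Y\to \pi^*E^\vee(\xi)\to T_{Y/\mathbb P^n}\to0,\qquad 0\to T_{Y/\mathbb P^n}\to T_Y\to\pi^*T_{\mathbb P^n}\to0 .$$
As $R\pi_*\mathcal O(-\xi)=0$, they give $R\pi_*T_Y(-\xi)=E^\vee$. So $H^q(E^\vee(t))=0$ for $q\ge2$ and $t>-i$. Part (a) follows by Serre duality.

For (b), the first sequence gives $R\pi_*T_{Y/\mathbb P^n}=\mathcal End\,E/\mathcal O$. Since $n\ge 3$, we have $H^2_*(\mathcal O)=H^1_*(T_{\mathbb P^n})=0$. The second sequence then gives the injection. ∎

The next argument is an algebraic form of Skoda's division method.

**Lemma 3.2.** *If $H^1_*(E)\ne0$, then $d=n-1$, the class $\xi$ is not big, and $\operatorname{Hom}(\Omega(2),E)\neq0$.*

*Proof.* Choose $0\ne\zeta\in H^1(E(-a))$ with $a$ minimal. Then $a\ge2$ by Lemma 3.1, and every linear form kills $\zeta$. By the Euler sequence, there is a map $\Omega\to E(-a)$ sending the generator of $H^1(\Omega)$ to $\zeta$. It induces a nonzero map
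$$\pi^*\Omega(2)\to\mathcal O_Y(\xi+(2-a)H).$$
Choose a birational morphism $Y'\to Y$, with $Y'$ smooth and projective, on which the image of this map becomes a line bundle $\mathcal O(J)$. This line bundle is globally generated, because $\Omega(2)$ is.

Under the isomorphism $H^1(E(-a))\cong H^1(Y',\xi-aH+K_{Y'/Y})$, the class $\zeta$ comes from
$$H^1(Y',J-2H+K_{Y'/Y})=H^1\big(Y',K_{Y'}+J+r\xi+(i-2)H\big).$$
This group is therefore nonzero. By Kawamata–Viehweg vanishing, the nef divisor $J+r\xi+(i-2)H$ is not big. Hence $i=2$ and $\xi$ is not big.

Finally, $\xi-(a-2)H$ is effective. If $a>2$, adding the ample class $\xi+(a-2)H$ would show that $\xi$ is big. So $a=2$. ∎

## 4. The case c₁ = n − 1

Keep the notation of §3. Assume in addition that $E$ is reduced and globally generated, with $d=n-1$. Thus $-K_Y=r\xi+2H$.

Let $\varphi\colon Y\to Y_0$ be the Stein factorization of the morphism defined by $|\xi|$. The map $\pi$ embeds each fibre of $\varphi$ in $\mathbb P^n$, so we may speak of lines and planes in the fibres.

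Put $p(E)=c_1(E)^2-2c_2(E)\in\mathbb Z$. The two Euler sequences give
$$2\operatorname{ch}_2(T_Y)=(n+1+p(E))H^2-2(n-1)H\xi+r\xi^2. \tag{4.1}$$
Since $p(P(E))=-p(E)$, we will be free to assume that $p(E)\ge0$. The next two lemmas show that, for $n\ge4$ and $E\not\cong\Omega(2)$, this forces hypothesis (3) of Theorem D.

**Lemma 4.1.** *Suppose that $\varphi$ is not birational and $E\not\cong\Omega(2)$. Then $\operatorname{Hom}(\Omega(2),E)=0$. If $n\ge4$, then also $p(E)<0$.*

*Proof.* Let $Z$ be a general fibre of $\varphi$, of dimension $f\ge1$. It is smooth and connected, its normal bundle is trivial, and $-K_Z=2H|_Z$.

**Case $f\ge2$.** On a projective manifold with nef anticanonical class, $c_2$ has nonnegative intersection with products of nef divisors [Ou, Corollary 1.5]. By (4.1),
$$(n+1+p(E))\,H^f\cdot Z=(c_1(Z)^2-2c_2(Z))\cdot H^{f-2}\le4H^f\cdot Z .$$
So $p(E)\le 3-n$.

Write $\mathbb P^n$ as the space of lines in a vector space $V$. A nonzero map $\Omega(2)\to E$ would give a nonzero map $\Omega(2)|_Z\to\mathcal O_Z$. Since $T_{\mathbb P^n}(-2)\subset\Lambda^2V\otimes\mathcal O$, this is a nonzero bivector $\omega$ with $\omega\wedge z=0$ for all $z\in Z$. Then $Z$ would lie in a line, which is impossible.

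**Case $f=1$.** Now $Z$ is a line. Sending a general point of $Y$ to the fibre through it defines a rational map $\gamma$ from $Y$ to the Grassmannian $\mathbb G$ of lines. Let $\mathcal M$ be the line bundle on $Y$ extending $\gamma^*\mathcal O_{\mathbb G}(1)$.

The point–line incidence variety is $\operatorname{Proj}\operatorname{Sym}\Omega(2)$. So we get a map $\pi^*\Omega(2)\to\mathcal M$ that is surjective in codimension one. As $\mathcal M$ is trivial on $Z$, we have $\mathcal M=\mathcal O(\lambda\xi)$ for some integer $\lambda$.

Let $\Sigma$ be the intersection of $m-2$ general members of $|\xi|$. It is a smooth irreducible surface, fibred over a smooth curve. All its fibres have $H$-degree one, so it is a $\mathbb P^1$-bundle. Thus $\operatorname{ch}_2(T_\Sigma)=0$. Since $\xi^2\cdot\Sigma=0$, we also have $\operatorname{ch}_2(T_Y)\cdot\Sigma=0$.

The base curve of $\Sigma$ maps to $\mathbb G$ with Plücker degree $H^2\cdot\Sigma$. The indeterminacy locus of $\gamma$ meets $\Sigma$ in a finite set. Hence $\lambda\,\xi H\cdot\Sigma=H^2\cdot\Sigma\ge0$. As $\xi H\cdot\Sigma>0$, formula (4.1) gives
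$$\lambda\,(n+1+p(E))=2(n-1),\qquad\lambda\ge1 .$$

Suppose $\lambda\ge2$. Then $p(E)\le-2$. Moreover, $\Omega(2)|_Z=\mathcal O(1)^{n-1}\oplus\mathcal O$ has only one map to $\mathcal O_Z$, up to scalars. So any map $\pi^*\Omega(2)\to\mathcal O(\xi)$ factors through $\mathcal M$. It must vanish, because $(1-\lambda)\xi$ is not effective. The lemma holds in this case.

It remains to show that $\lambda=1$ implies $E\cong\Omega(2)$. If $\lambda=1$, then $p(E)=n-3=p(\Omega(2))$, and the map $\pi^*\Omega(2)\to\mathcal M$ gives a map $u\colon\Omega(2)\to E$. For a line $\ell$, consider the map of $(n-1)$-dimensional spaces
$$u_\ell\colon H^0(\Omega(2)|_\ell(-1))\to H^0(E|_\ell(-1)).$$

*The map $u_\ell$ is bijective for $\ell=\pi(Z)$.* Let $G$ be a globally generated bundle with a map $\tau\colon G\to\mathcal O_\ell$. Then $H^0(\tau)$ induces a map $P(G)^\vee\to\mathcal I_\ell$, and hence a map
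$$c_\tau\colon H^0(G|_\ell(-1))\xrightarrow{\ \sim\ }H^1(P(G)^\vee|_\ell(-1))\to H^1\big((\mathcal I_\ell/\mathcal I_\ell^2)(-1)\big)\cong\mathbb C^{n-1}.$$
This construction is functorial in $(G,\tau)$. The fibre $Z$ gives a map $\sigma\colon E\to\mathcal O_\ell$ with $\sigma u\ne0$.

The map $P(\Omega(2))^\vee\to\mathcal I_\ell$ induced by $\sigma u$ is surjective. Indeed, the Koszul relations among the sections $x_a\,dx_b-x_b\,dx_a$ map onto the linear forms vanishing on $\ell$. So $c_{\sigma u}=c_\sigma\circ u_\ell$ is surjective, and $u_\ell$ is bijective.

*The map $u_\ell$ is bijective for every line.* For $G$ globally generated, the spaces $H^0(G|_\ell(-1))$ form a vector bundle on $\mathbb G$. By Grothendieck–Riemann–Roch, its first Chern class is $\frac12(p(G)-c_1(G))$ times the Plücker class. This number is the same for $\Omega(2)$ and $E$. Therefore $\det u_\ell$ is a nonzero section of the trivial line bundle, and it vanishes nowhere.

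*The map $u$ is an isomorphism.* Let $\mathcal C$ be the cone of $u$. We have shown that $R\Gamma(\mathcal C|_\ell(-1))=0$ for every line $\ell$.

Blow up a point of $\mathbb P^n$, with exceptional divisor $\Gamma$. The projection of the blow-up to $\mathbb P^{n-1}$ is given by $|H-\Gamma|$, and its fibres are lines. So $\mathcal C(-H-j(H-\Gamma))$ has no cohomology, for any $j$. For $0\le j\le n-1$, the derived direct image of $\mathcal O(j\Gamma)$ on $\mathbb P^n$ is $\mathcal O$. Hence $R\Gamma(\mathcal C(t))=0$ for $-n\le t\le-1$.

By Beilinson's theorem, $\mathcal C\cong R\Gamma(\mathcal C)\otimes\mathcal O$. Thus $\ker u$ and $\operatorname{coker}u$ are trivial bundles. The cokernel is zero because $H^0(E^\vee)=0$. Since $H^1(E^\vee)=0$, the kernel is a direct summand of $\Omega(2)$, so it is zero too. ∎

**Lemma 4.2.** *Suppose that $\varphi$ is birational and $H^2(Y,T_Y(-2H))\neq0$. Then $p(E)\le3-n$.*

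*Proof.* Put $L=\mathcal O(r\xi)$, the pullback of an ample line bundle on $Y_0$. Then $T_Y(-2H)=\Omega_Y^{m-1}\otimes L$. Fix a nonzero class $\zeta\in H^2(\Omega_Y^{m-1}\otimes L)$.

We will use twice that pullback by a surjective generically finite morphism of projective manifolds is injective on $H^q(\Omega^j\otimes L)$. This holds because pullback multiplies the Serre pairing by the degree.

*Step 1: $\zeta$ survives on an exceptional divisor.* Let $\mu\colon Y'\to Y$ be a log resolution of the exceptional locus of $\varphi$ that is an isomorphism elsewhere. Let $\Delta=\sum\Delta_k$ be the reduced preimage of that locus. Steenbrink's theorem [St, Theorem 2], applied to $Y'\to Y_0$, states that
$$H^q\big(Y',\Omega^j_{Y'}(\log\Delta)(-\Delta)\otimes L\big)=0\qquad(j+q>m).$$
Apply it with $(j,q)=(m-1,2)$ to the sequence
$$0\to\Omega^{m-1}_{Y'}(\log\Delta)(-\Delta)\to\Omega_{Y'}^{m-1}\to\bigoplus_k\omega_{\Delta_k}\to0 .$$
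We find a component $D'$ of $\Delta$ on which $\zeta$ pulls back to a nonzero class in $H^2(D',\omega_{D'}\otimes L)$.

The image $D=\mu(D')$ is a divisor, since otherwise all $(m-1)$-forms on $Y$ would pull back to zero on $D'$. The map $D'\to D$ is birational. As $Y$ has Picard number two, $\varphi$ is an extremal divisorial contraction. So its exceptional locus is exactly $D$.

*Step 2: a holomorphic form on the fibres.* Let $\psi\colon D'\to D_0$ be the Stein factorization of $D'\to Y_0$. By Kollár's theorem [Ko1, Theorem 2.1], the sheaves $R^j\psi_*\omega_{D'}$ are torsion free, and their ample twists have no higher cohomology.

Hence $R^2\psi_*\omega_{D'}$ has positive rank. So a general fibre $Z$ of $\psi$ has $H^2(Z,\omega_Z)\ne0$. Put $f=\dim Z\ge2$. By Serre duality and Hodge symmetry, $Z$ carries a nonzero holomorphic $(f-2)$-form $\eta$.

*Step 3: $D$ is covered by contracted planes.* Since $-K_Y$ is $\varphi$-ample, $D$ is covered by contracted rational curves [Ka]. Choose a component of $\operatorname{Hom}(\mathbb P^1,Y)$ whose curves are contracted, cover $D$, and have the least possible $H$-degree $k$. This family is generically unsplit, and its anticanonical degree is $2k$. By the Ionescu–Wiśniewski inequality [Ko2, IV.2.6], its members through a general point $x\in D$ sweep out a locus of dimension at least
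$$m+2k-1-\dim D=2k .$$

Take $x$ very general. We may regard it as a point of a general fibre $Z$, with $\eta(x)\neq0$. The curves through $x$ lift to free curves $c\colon\mathbb P^1\to Z$. Thus $c^*T_Z$ is the sum of an ample bundle $T^+$ and a trivial bundle.

Exterior powers of $c^*\Omega_Z$ have no summand of positive degree, so contraction with $\eta$ vanishes on $T^+$. Hence the fibre of $T^+$ at $x$ lies in
$$U=\{v\in T_xZ: v\,\lrcorner\,\eta(x)=0\}.$$
Since $\eta(x)$ is a nonzero $(f-2)$-form, $\dim U\le2$.

The tangent direction of $c$ lies in $T^+$, and so does every first-order deformation of $c$ fixing $x$. So the curves through $x$ sweep out a locus of dimension at most two. It follows that $k=1$. We obtain infinitely many lines through $x$, all tangent to $U$. They fill a plane contracted by $\varphi$.

*Step 4: $\zeta$ survives on a plane.* By Step 3, there are a projective manifold $T$ of dimension $m-3$, a $\mathbb P^2$-bundle $\mathcal P\to T$, and a surjection $\mathcal P\to D$ that maps each fibre isomorphically onto a contracted plane.

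Some smooth birational model of $\mathcal P$ is generically finite over $D'$. By Step 1, $\zeta$ therefore pulls back to a nonzero element of
$$H^2(\mathcal P,\omega_{\mathcal P}\otimes L)=H^0(T,\omega_T\otimes L).$$
Here $L$ descends to $T$ because the planes are contracted. Evaluating at a general point of $T$, we see that $\zeta$ restricts to a nonzero class in $H^2(\Pi,T_Y|_\Pi(-2))$ for a general plane $\Pi$ of the family.

*Step 5: the normal bundle of $\Pi$.* The normal bundle $\mathcal N$ of $\Pi$ in $Y$ has rank $m-2$ and degree $2-3=-1$. The differential of $\mathcal P\to Y$ gives an injection $\mathcal O_\Pi^{m-3}\to\mathcal N$. Let $\mathcal N_0$ be the saturation of its image, of degree $e\ge0$. Then $\mathcal N/\mathcal N_0=\mathcal I_W(-1-e)$ for a finite subscheme $W\subset\Pi$.

We have $H^2(T_\Pi(-2))=0$. Also $H^2(\mathcal N_0(-2))=0$, since this group is a quotient of $H^2(\mathcal O_\Pi(-2))^{m-3}$. So $\zeta$ has nonzero image in
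$$H^2(\mathcal I_W(-3-e))=H^2(\mathcal O_\Pi(-3-e)).$$
Every linear form kills $\zeta$, because $H^2(Y,T_Y(-H))=0$ by Lemma 3.1(b). But the socle of $H^2_*(\mathcal O_\Pi)$ lies in degree $-3$. Therefore $e=0$ and $\mathcal N_0=\mathcal O_\Pi^{m-3}$. Restricting (4.1) to $\Pi$ gives
$$n+1+p(E)=2\operatorname{ch}_2(T_\Pi)+2\operatorname{ch}_2(\mathcal N)=3+1-2\operatorname{length}W\le4. \qquad ∎$$

## 5. Proofs of the main results

**Lemma 5.1.** *Let $E$ be a bundle on $\mathbb P^n$, $n\ge2$, with $\operatorname{hd}E\le1$. Let $0\to L_1\to L_0\to E\to0$ be the sheafified minimal free resolution of $H^0_*(E)$.*

- (a) *If $\operatorname{rk}E<n$, then $E$ splits.*
- (b) *If $E$ is globally generated and $c_1(E)\le n-1$, then $L_1=B^\vee$ and $L_0=A\oplus\mathcal O^k$, with $A,B$ sums of ample line bundles. If $E$ is also reduced, then $E\cong A\oplus P(B)$.*

*Proof.* The Eagon–Northcott bound on the height of an ideal of maximal minors has the following consequence.

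($*$) If a matrix with entries in $\mathfrak m$ defines a surjection from a split bundle onto a nonzero split bundle, then its kernel has rank at least $n$.

Applying ($*$) to $L_0^\vee\to L_1^\vee$ proves (a).

For (b), decompose according to the degrees of the summands:
$$L_1=L_1^{\ge0}\oplus L_1^{-},\qquad L_0=L_0^+\oplus\mathcal O^k\oplus L_0^- .$$
By minimality, $L_1^{\ge0}$ is a subbundle of $L_0^+$. Call the quotient $A'$.

The cokernel of $L_1^-\to L_0^-$ is a quotient of $E$ in which all global sections of $E$ map to zero. So this map is surjective. Call its kernel $B'$.

Both $A'(-1)$ and $B'^\vee(-1)$ are globally generated. Therefore
$$n-1\ge c_1(E)=c_1(A')-c_1(B')\ge\operatorname{rk}A'+\operatorname{rk}B'.$$
By ($*$) and its dual, $L_1^{\ge0}=L_0^-=0$. This proves the first assertion.

Dualizing gives $0\to E^\vee\to A^\vee\oplus\mathcal O^k\to B\to0$. If $E$ is reduced, this identifies $\mathcal O^k\to B$ with the evaluation map of $B$. The map $A^\vee\to B$ factors through the evaluation map, because $H^0(B)\otimes S_a\to H^0(B(a))$ is surjective for $a\ge0$. Hence $E^\vee\cong A^\vee\oplus P(B)^\vee$. ∎

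*Proof of Theorem A.* Suppose that $E$ is neither $\Omega(2)$ nor $\Omega^{n-2}(n-1)$. Then neither $E$ nor $P(E)$ is isomorphic to $\Omega(2)$. By Lemma 5.1 it suffices to prove $\operatorname{hd}E\le1$. This is automatic for $n=2$, so let $n\ge3$.

The defining sequence of $P(E)$ and Serre duality give
$$H^q(E(t))\cong H^{n-1-q}\big(P(E)(-t-n-1)\big)^\vee\qquad(1\le q\le n-2). \tag{5.1}$$
So $\operatorname{hd}E\le1$ if and only if $\operatorname{hd}P(E)\le1$. We may therefore assume that both bundles have rank at least two. After interchanging them if necessary, we may also assume that $p(E)\ge0$.

Lemma 3.2, together with Lemma 4.1 when $c_1=n-1$, gives $H^1_*(E)=H^1_*(P(E))=0$. By (5.1), hypothesis (1) of Theorem D holds. This finishes the proof for $n\le4$, so let $n\ge5$.

Hypothesis (2) follows from Lemma 3.1(a). If $c_1\le n-2$, hypothesis (3) follows from Lemma 3.1(b).

If $c_1=n-1$, then $p(E)\ge0$ forces $\varphi$ to be birational, by Lemma 4.1. Lemma 4.2 then gives $H^2(Y,T_Y(-2H))=0$, and (3) again follows from Lemma 3.1(b).

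Theorem D now gives $\operatorname{hd}E\le1$. ∎

*Proof of Corollary B.* Let $E=\mathcal O^t\oplus(E'/\mathcal O^s)$ be globally generated, with $E'$ reduced. If $c_1=0$, then $E$ is trivial, so assume $c_1\ge1$. Since $\operatorname{rk}E\le n-2$, we have $c_{n-1}(E')=0$. This excludes case (2) of Theorem A, because
$$c_{n-1}(\Omega(2))=\lceil n/2\rceil,\qquad c_{n-1}(P(\Omega(2)))=\deg\mathbb G>0 .$$
So $\operatorname{hd}E'\le1$, and hence $\operatorname{hd}E\le1$. Lemma 5.1(a) shows that $E$ splits.

Now let $E$ be nef, with $c_1\le n-2$ and $2\le\operatorname{rk}E\le n-2$. Lemma 3.2 gives $H^1_*(E)=0$. For $t\ge-n$, the bundle $E(t+n+1)$ is ample, so Le Potier's theorem gives $H^{n-2}(E(t))=0$. For $t<-n$, the same group vanishes by Lemma 3.1(a). Lemma 3.1 also supplies hypotheses (2) and (3) of Theorem D. Thus $\operatorname{hd}E\le1$, and $E$ splits by Lemma 5.1(a). ∎

*Proof of Corollary C.* Restrict $\mathcal F$ successively to general hyperplanes, down to $\mathbb P^{d+2}$. Each restriction is reflexive, and the last is a globally generated bundle with $c_1=d$. By Theorem A and Lemma 5.1(b), its module of sections has a minimal resolution of the stated form.

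It remains to lift such a resolution from $\mathcal F|_\Lambda$ to $\mathcal F$, where $\Lambda=\{x=0\}$ is a hyperplane of dimension at least three. The resolution gives $H^1_*(\mathcal F|_\Lambda)=0$, so multiplication by $x$ is surjective on $H^1_*(\mathcal F)$. As $\mathcal F$ is reflexive, this module vanishes in sufficiently negative degrees. Hence it is zero.

Therefore $H^0_*(\mathcal F)/xH^0_*(\mathcal F)=H^0_*(\mathcal F|_\Lambda)$. Since $x$ is a nonzerodivisor, the two modules of sections have the same graded Betti numbers. ∎
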